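\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Nag}{\operatorname{Nagata}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\med}{med}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Square-root bounds for Lipschitz extension]{Square-root bounds for Lipschitz extension from spaces of finite Nagata dimension}
\author{Claude}
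\date{Autonomous unpublished manuscript}
\keywords{Nagata dimension, Lipschitz extension, Hadamard space, minor-free graph, cut sparsifier}
\subjclass[2020]{Primary 54C20; Secondary 30L05, 46B85 and 54F45}

\begin{abstract}
Suppose that a subset of a metric space has Nagata dimension at most $n$ with constant $c$. We show that every $1$-Lipschitz map from this subset to a Hadamard space or to an $L_1$-space has an extension with Lipschitz constant $O(c\sqrt{\log(n+2)})$. The best previous bound was $O(c\log(n+2))$. Neither the square root nor the linear dependence on $c$ can be improved, even for Hilbert targets. For these targets we obtain quadratic improvements of the known extension theorems for doubling spaces and minor-free graphs. It also follows that $K_r$-minor-free graphs have cut sparsifiers of quality $O(\sqrt{\log r})$. Finally, we give a negative answer to a question of Basso and Sidler.
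\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of main result}
Let $Z$ be a non-empty subset of a metric space $X$ and let $f\colon Z\to Y$ be $1$-Lipschitz. We ask how small the Lipschitz constant of an extension $F\colon X\to Y$ can be made when nothing is assumed about $X$. Johnson and Lindenstrauss \cite{JL} proved that $O(\sqrt{\log\#Z})$ is possible if $Z$ is finite and $Y$ is a Hilbert space. Our main result replaces cardinality by dimension in this theorem, and it allows more general targets.

\begin{definition}
Let $n\geq0$ be an integer and $c\geq1$. A metric space $Z$ satisfies $\Nag(n,c)$ if for every $s>0$ it has a covering by sets of diameter at most $cs$ such that each subset of diameter at most $s$ meets at most $n+1$ of them.
\end{definition}

The \emph{Nagata dimension} of $Z$ is the least $n$ for which this holds with some $c$. A \emph{Hadamard space} is a complete $\operatorname{CAT}(0)$ space, of any dimension. Banach spaces are real and logarithms are natural.

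\begin{theorem}\label{thm:main}
Let $X$ be a metric space and suppose that $Z\subset X$ satisfies $\Nag(n,c)$. Let $Y$ be a Hadamard space or an $L_1$-space. Then every $1$-Lipschitz map $f\colon Z\to Y$ has an extension $F\colon X\to Y$ with Lipschitz constant at most
\[
805\,c\,\sqrt{1+\log(n+1)}.
\]
\end{theorem}

A space with $n+1$ points satisfies $\Nag(n,1)$, so this contains the theorem of Johnson and Lindenstrauss up to the value of the constant.

That some Lipschitz extension exists is due to Lang and Schlichenmaier \cite{LS}. Naor and Silberman \cite{NS} gave a bound polynomial in $n$. Basso and Sidler \cite{BS} obtained the constant $8c$ for $n=0$ by means of weighted trees, and Basso \cite{Basso} later proved the bound $O(c\log(n+2))$ for all $n$. These results hold for all Banach targets and do not exploit the curvature of $Y$. The geometry of the target is used in Ball's extension theorem \cite{Ball}, which was carried over to Hadamard spaces by Mendel and Naor \cite{MN} and applies to $\ell_1$ by recent work of OpenAI \cite{OAI}. That theorem, however, requires the ambient space $X$ to have Markov type $2$.

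Theorem~\ref{thm:main} says nothing about general Banach targets, and we do not improve the logarithmic bound for them.

\subsection{Applications}
A metric space is \emph{$\lambda$-doubling} if each closed ball can be covered by $\lambda$ closed balls of half the radius. For such spaces, Lee and Naor \cite{LN} proved the extension bound $O(\log\lambda)$. This generalizes the bound $O(N)$ of Johnson, Lindenstrauss and Schechtman \cite{JLS} for $N$-dimensional normed spaces. For our targets one may take the square root of both.

\begin{corollary}\label{cor:doubling}
Let $Z$ be a subset of a metric space $X$, let $Y$ be a Hadamard space or an $L_1$-space, and let $f\colon Z\to Y$ be $1$-Lipschitz.
\begin{enumerate}
\item If $Z$ is $\lambda$-doubling, then $f$ has a $1610\sqrt{1+2\log\lambda}$-Lipschitz extension to $X$.
\item If $Z$ is isometric to a subset of an $N$-dimensional normed space, then $f$ has a $2700\sqrt N$-Lipschitz extension to $X$.
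\end{enumerate}
\end{corollary}

For graphs without a $K_r$ minor, the padded decompositions of Conroy and Filtser \cite{CF} and the theorem of \cite{LN} give the bound $O(\log r)$. The same improvement occurs here.

\begin{corollary}\label{cor:minor}
There is a universal constant $C_0$ with the following property. Suppose that $Z\subset X$ is isometric to a set of vertices of a finite connected weighted $K_r$-minor-free graph, where $r\geq3$. Then every $1$-Lipschitz map from $Z$ to a Hadamard space or an $L_1$-space has a $C_0\sqrt{\log r}$-Lipschitz extension to $X$.
\end{corollary}

Let $G$ be a finite connected graph with non-negative edge capacities, and let $U$ be a set of its vertices. For $S\subset U$, write $\kappa(S)$ for the least capacity of a cut of $G$ separating $S$ from $U\setminus S$. Following Moitra \cite{Moitra}, a \emph{cut sparsifier of quality $Q$} is a capacitated graph with vertex set $U$ in which, for every $S\subset U$, the cut $(S,U\setminus S)$ has capacity between $\kappa(S)$ and $Q\kappa(S)$.

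\begin{corollary}\label{cor:cut}
If $G$ is $K_r$-minor-free, then for every $U$ there is a cut sparsifier of quality $C_0\sqrt{\log r}$.
\end{corollary}

To our knowledge, the best previous bound depending only on $r$ was $O(\log r)$, which follows from \cite{CF} and \cite{MM}.

\subsection{Sharpness of Theorem~\ref{thm:main}}
One family of examples shows that the dependence on each of the two parameters is optimal.

\begin{theorem}\label{thm:lower}
Let $N\geq1$ and let $E$ be $\ell_1^N$ or $\ell_2^N$. There are a normed space $X$, a finite set $Z\subset X$ and an isometric embedding $f\colon Z\to E$ such that every extension $F\colon X\to E$ has Lipschitz constant at least $\sqrt N/4$. The set $Z$ satisfies both $\Nag(5^N-1,2)$ and $\Nag(0,2\sqrt N)$. It is $5^N$-doubling and has at most $(3\sqrt N)^N$ points.
\end{theorem}

Thus the optimal constant in Theorem~\ref{thm:main} has order $\sqrt{\log(n+2)}$ when $c=2$, and order $c$ when $n=0$. Both parts of Corollary~\ref{cor:doubling} are sharp up to a universal factor. Since a graph with fewer than $r$ vertices has no $K_r$ minor, Corollary~\ref{cor:minor} is sharp up to a factor of order $\sqrt{\log\log r}$. The proof of Theorem~\ref{thm:lower} is a version of the classical passage from Lipschitz maps to projection constants \cite{Grunbaum,Lind,JL,MM}. We include it in order to keep track of the Nagata constants.

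\subsection{A generalization of Theorem~\ref{thm:main}}
We isolate what the proof needs from the domain and from the target. The condition on the domain is a weighted Nagata condition $W(m,c)$, which also holds for spaces with padded decompositions; see Definition~\ref{def:weighted}. The condition on the target is the existence of a \emph{concave spread}; see Definition~\ref{def:spread}. This is a functional on probability measures, such as the variance, whose concavity controls the motion of a center.

\begin{theorem}\label{thm:general}
Suppose that $Z\subset X$ satisfies $W(m,c)$. Let $Y$ be a complete metric space with a conical bicombing and a concave spread with constant $\gamma$. Then every $1$-Lipschitz map $f\colon Z\to Y$ has an extension to $X$ with Lipschitz constant at most
\[
\bigl(91\gamma\sqrt{1+\log m}+532\bigr)\,c.
\]
\end{theorem}

This also covers $L_p$ and the Schatten class $S_p$ for $1<p\leq2$, with $\gamma=3/\sqrt{p-1}$.

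Here is an outline of the proof. The usual construction averages values of $f$ against a partition of unity that depends only on $X$ and $Z$. Its weights move at speed of order $\log m$ in total variation, and the average may move just as fast. We let the weights depend on $f$. At each point they maximize a functional that rewards the spread of the values being averaged. The weights may still move at speed $\log m$, but the concavity of the spread resists exactly those changes that move the center. The center then has speed of order $\sqrt{\log m}$. This is carried out at one scale in Proposition~\ref{prop:scale}, and the scales are joined along geodesics.

Some ingredients come from elsewhere. Without the spread, our weights would be truncated distance functions raised to a power of order $\log m$, much as in \cite{Basso}. The term producing them is the Tsallis regularizer from online learning; see \cite{ALT}. The idea of replacing the mean in $L_1$ by an expected median, which amounts to composing cut probabilities with the cubic $3u^2-2u^3$, is taken from our recollection of the argument in \cite{OAI}. No result of that paper is used.

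\subsection{Approximation by minor-free graphs?}
Basso and Sidler \cite{BS} proposed a different route to explicit extension theorems. They asked whether a space of Nagata dimension at most $n$ has a dense subset that is bilipschitz equivalent, with controlled distortion, to a weighted $K_{n+3}$-minor-free graph. Their main theorem is the case $n=0$. In all other cases the answer is negative, for an elementary reason.

\begin{proposition}\label{prop:question}
For every $t\geq3$ there is a compact space $X$ of Nagata dimension one with the following property. Every connected weighted graph that is bilipschitz equivalent to a dense subset of $X$ has a $K_t$ minor.
\end{proposition}

Our lower bounds treat $n$ and $c$ separately, which leaves the following open.

\begin{question}
Is the order $c\sqrt{\log(n+2)}$ in Theorem~\ref{thm:main} optimal when $n$ and $c$ are both large?
\end{question}

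\section{Preliminaries}

\subsection{Metric notions}
We write $B(z,s)$ for a closed ball. Weighted graphs have positive edge lengths, and their vertex sets carry the shortest-path metric. For a finitely supported signed measure or vector, $\|\cdot\|_1$ is the sum of the absolute values of its entries.

A \emph{conical bicombing} on $Y$ assigns to all $y_0,y_1\in Y$ a constant-speed geodesic $t\mapsto\sigma(y_0,y_1,t)$, $t\in[0,1]$, from $y_0$ to $y_1$, in such a way that
\begin{equation}\label{eq:conical}
d\bigl(\sigma(y_0,y_1,t),\sigma(y_0',y_1',t)\bigr)\leq(1-t)\,d(y_0,y_0')+t\,d(y_1,y_1').
\end{equation}
Linear segments in a Banach space and geodesics in a Hadamard space have this property; see \cite[Chapter II.2]{BH}.

Let $K\geq1$. We call $Y$ \emph{$2$-convex with constant $K$} if for all $y_0,y_1\in Y$ there is $\bar y\in Y$ such that
\begin{equation}\label{eq:convex}
d(\bar y,y)^2\leq\tfrac12d(y_0,y)^2+\tfrac12d(y_1,y)^2-\frac{d(y_0,y_1)^2}{4K^2}
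\end{equation}
for every $y\in Y$. Hadamard spaces satisfy this with $K=1$; see \cite[Chapter II.1]{BH}. For $1<p\leq2$, the spaces $L_p$ and $S_p$ satisfy it with $K=1/\sqrt{p-1}$; see \cite{BCL}.

\subsection{Weighted coverings}

\begin{definition}\label{def:weighted}
Let $m,c\geq1$ be real numbers. A metric space $Z$ satisfies $W(m,c)$ if for every $s>0$ there are non-empty sets $B_i\subset Z$ with $\diam B_i\leq cs$ and weights $w_i>0$ such that:
\begin{enumerate}
\item[(W1)] for each $z\in Z$, the sets containing $z$ have total weight at least $1$;
\item[(W2)] each subset of diameter at most $s$ meets only finitely many $B_i$, and these have total weight at most $m$.
\end{enumerate}
\end{definition}

This property passes to non-empty subsets. Taking all weights equal to $1$ shows that $\Nag(n,c)$ implies $W(n+1,c)$.

\begin{lemma}\label{lem:doubling}
A $\lambda$-doubling space, with $\lambda$ an integer, satisfies $\Nag(\lambda^2-1,2)$. A subset of an $N$-dimensional normed space is $5^N$-doubling and satisfies $\Nag(5^N-1,2)$.
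\end{lemma}

\begin{proof}
Fix $s>0$ and a maximal set $A$ whose points have pairwise distances greater than $s$. The balls $B(a,s)$, $a\in A$, cover the space. If a set of diameter at most $s$ contains $z$ and meets $B(a,s)$, then $a\in B(z,2s)$. In a $\lambda$-doubling space, $B(z,2s)$ is covered by $\lambda^2$ balls of radius $s/2$, each containing at most one point of $A$.

In an $N$-dimensional normed space, comparing volumes shows that a ball of radius $2s$ contains at most $5^N$ points with pairwise distances greater than $s$. This gives both remaining assertions.
\end{proof}

\subsection{Padded decompositions}
We use the following theorem.

\begin{theorem}[Conroy and Filtser \cite{CF}]\label{thm:CF}
There are universal constants $C_1>0$ and $\delta\in(0,1]$ with the following property. For every finite connected weighted $K_r$-minor-free graph and every $\Delta>0$, there is a random partition of the vertices into parts of diameter at most $\Delta$ such that, for each vertex $z$, the ball $B(z,\delta\Delta)$ lies in a single part with probability at least $r^{-C_1}$.
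\end{theorem}

\begin{lemma}\label{lem:padded}
The vertex set of such a graph satisfies $W(r^{C_1},1/\delta)$.
\end{lemma}

\begin{proof}
Apply Theorem~\ref{thm:CF} with $\Delta=s/\delta$. For each partition $P$ of probability $\pi(P)>0$ and each part $C\in P$, take the set $\{z:B(z,s)\subset C\}$, if it is non-empty, with weight $r^{C_1}\pi(P)$. The probability bound gives (W1). A set of diameter at most $s$ that meets the set associated with $(P,C)$ is contained in $C$. It therefore meets at most one set for each $P$, and (W2) follows.
\end{proof}

\subsection{A strongly convex regularizer}

\begin{lemma}\label{lem:regularizer}
Let $m\geq1$ and $k=1+\log m$. Let $(w_i)_{i\in I}$ be finitely many positive numbers with sum at most $m$. For a probability vector $p$ on $I$, set
\begin{equation}\label{eq:R}
R(p)=\sum_iw_i\,(p_i/w_i)^{1+1/k}.
\end{equation}
Then all probability vectors $p,q$ satisfy
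\[
R(p)+R(q)-2R\Big(\frac{p+q}2\Big)\geq\frac{\|p-q\|_1^2}{4ek}.
\]
\end{lemma}

\begin{proof}
We may discard the indices with $p_i=q_i=0$. Put $v=q-p$ and $g(t)=R(p+tv)$. For $0<t<1$, the numbers $r_i=(p_i+tv_i)/w_i$ are positive and
\[
g''(t)\geq\frac1k\sum_i\frac{v_i^2}{w_i\,r_i^{1-1/k}}.
\]
By H\"older's inequality and $\sum_i w_ir_i=1$,
\[
\sum_iw_i\,r_i^{1-1/k}\leq\Big(\sum_iw_i\Big)^{1/k}\leq m^{1/k}\leq e.
\]
The Cauchy--Schwarz inequality now gives $g''\geq\|v\|_1^2/(ek)$ on $(0,1)$. Since $g$ is continuous on $[0,1]$, we have $g(0)+g(1)-2g(1/2)\geq\frac14\inf g''$.
\end{proof}

\section{Concave spreads}

Let $\mathcal P(Y)$ be the set of finitely supported probability measures on $Y$. Let $\mathcal P_D(Y)$ consist of those whose support has diameter at most $D$.

\begin{definition}\label{def:spread}
A \emph{concave spread with constant $\gamma\geq1$} on $Y$ consists of a map $b\colon\mathcal P(Y)\to Y$ and functions $V_D\colon\mathcal P_D(Y)\to\R$, one for each $D>0$, with the following properties. Whenever $\mu,\nu\in\mathcal P(Y)$ and $\bar\mu=(\mu+\nu)/2$ belongs to $\mathcal P_D(Y)$,
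\begin{enumerate}
\item[(S1)] $d(b(\mu),y)\leq2D$ for all $y\in\supp\mu$;
\item[(S2)] $|V_D(\mu)-V_D(\nu)|\leq2D^2\,\|\mu-\nu\|_1$;
\item[(S3)] $V_D(\bar\mu)\geq\frac12V_D(\mu)+\frac12V_D(\nu)+\gamma^{-2}\,d(b(\mu),b(\nu))^2$.
\end{enumerate}
\end{definition}

The basic example is the barycenter together with the variance; compare \cite{Sturm}.

\begin{lemma}\label{lem:variance}
A complete metric space that is $2$-convex with constant $K$ has a concave spread with constant $3K$.
\end{lemma}

\begin{proof}
Put $\Phi_\mu(y)=\int d(y,y')^2\,d\mu(y')$ and $V(\mu)=\inf\Phi_\mu$. Integrating \eqref{eq:convex} gives
\[
V(\mu)\leq\tfrac12\Phi_\mu(y_0)+\tfrac12\Phi_\mu(y_1)-\frac{d(y_0,y_1)^2}{4K^2}
\]
for all $y_0,y_1\in Y$. Hence minimizing sequences are Cauchy, $\Phi_\mu$ has a unique minimizer $b(\mu)$, and
\begin{equation}\label{eq:variance}
\Phi_\mu(y)\geq V(\mu)+\frac{d(y,b(\mu))^2}{2K^2}\qquad(y\in Y).
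\end{equation}
Let $V_D=V$ for every $D$, and suppose that $\bar\mu\in\mathcal P_D(Y)$.

Since $V(\mu)\leq D^2$, some point of $\supp\mu$ is within $D$ of $b(\mu)$. All of $\supp\bar\mu$ is therefore within $2D$ of $b(\mu)$, which proves (S1). It also shows that
\[
V(\nu)\leq\Phi_\nu(b(\mu))\leq V(\mu)+4D^2\cdot\tfrac12\|\mu-\nu\|_1,
\]
and (S2) follows by symmetry. Finally, apply \eqref{eq:variance} to $\mu$ and $\nu$ at $y=b(\bar\mu)$. As $\Phi_{\bar\mu}=(\Phi_\mu+\Phi_\nu)/2$, we get
\[
V(\bar\mu)-\frac{V(\mu)+V(\nu)}2\geq\frac{d(y,b(\mu))^2+d(y,b(\nu))^2}{4K^2}\geq\frac{d(b(\mu),b(\nu))^2}{8K^2}.
\]
This proves (S3).
\end{proof}

Although $L_1$ is not uniformly convex, it has a concave spread as well.

\begin{lemma}\label{lem:L1}
Every space $L_1(\Omega)$ has a concave spread with constant $3$.
\end{lemma}

\begin{proof}
Let $y_1,y_2,y_3$ be independent samples from $\mu$, and define
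\[
b(\mu)=\E\med(y_1,y_2,y_3),\qquad V_D(\mu)=D\,\E\|y_1-y_2\|,
\]
where the median is taken pointwise. Suppose that $\bar\mu\in\mathcal P_D(L_1(\Omega))$.

Real numbers satisfy $|\med(a_1,a_2,a_3)-a|\leq\frac12\sum_j|a_j-a|$. So $\|b(\mu)-y\|\leq3D/2$ for $y\in\supp\mu$, which is (S1). Next,
\[
V_D(\mu)-V_D(\nu)=D\int\Big(\int\|y-y'\|\,d(\mu+\nu)(y')\Big)\,d(\mu-\nu)(y).
\]
The inner integral lies in $[0,2D]$ on $\supp\bar\mu$, and (S2) follows.

For (S3), fix representatives of the finitely many functions in $\supp\bar\mu$. They vanish outside a $\sigma$-finite set, so Fubini's theorem applies below. On $\Omega\times\R$, put
\[
G(\omega,t)=\mu\{y:y(\omega)>t\},\qquad H(\omega,t)=\nu\{y:y(\omega)>t\},
\]
and $M=(G+H)/2$. Integrals in the rest of the proof are over $\Omega\times\R$.

We have $\E\|y_1-y_2\|=2\int G(1-G)$, and likewise for $\nu$ and $\bar\mu$. Thus $\int M(1-M)\leq D/2$ and
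\begin{equation}\label{eq:gap}
V_D(\bar\mu)-\frac{V_D(\mu)+V_D(\nu)}2=\frac D2\int(G-H)^2.
\end{equation}
The median of three samples from $\mu$ exceeds $t$ at $\omega$ with probability $\varphi(G(\omega,t))$, where $\varphi(u)=3u^2-2u^3$. The derivative $\varphi'(u)=6u(1-u)$ is concave and non-negative on $[0,1]$, so Jensen's inequality gives
\[
\|b(\mu)-b(\nu)\|\leq\int|\varphi(G)-\varphi(H)|\leq6\int|G-H|\,M(1-M).
\]
Using the Cauchy--Schwarz inequality and $M(1-M)\leq1/4$, we conclude that
\[
\|b(\mu)-b(\nu)\|^2\leq36\cdot\frac D8\int(G-H)^2.
\]
The right-hand side is $9$ times \eqref{eq:gap}.
\end{proof}

\section{Extending Lipschitz maps from spaces of finite Nagata dimension}

Let $X$, $Z$, $Y$ and $f$ be as in Theorem~\ref{thm:general}. Write
\[
\rho(x)=\dist(x,Z),\qquad k=1+\log m,\qquad\Lambda=91\gamma c\sqrt k.
\]
The main step is an approximate extension to a neighborhood of $Z$.

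\begin{proposition}\label{prop:scale}
For every $h>0$ there is a $\Lambda$-Lipschitz map $F_h\colon\{x\in X:\rho(x)<h\}\to Y$ such that
\begin{equation}\label{eq:close}
d(F_h(x),f(z))\leq44ch+d(x,z)
\end{equation}
for all $x$ in its domain and all $z\in Z$.
\end{proposition}

\begin{proof}
Take sets $B_i$ and weights $w_i$ as in Definition~\ref{def:weighted} with $s=6h$, and put $D=18ch$. Choose $z_i\in B_i$ and let $u_i(x)=\dist(x,B_i)$. For $x$ with $\rho(x)<h$, define
\[
I(x)=\{i:u_i(x)<3h\}.
\]
Picking a point within $3h$ of $x$ from each $B_i$, $i\in I(x)$, gives a set of diameter at most $s$. By (W2), the set $I(x)$ is finite and has total weight at most $m$. It is non-empty by (W1). Moreover, $d(z_i,z_j)\leq2cs+s\leq D$ for $i,j\in I(x)$.

A probability vector $p$ supported in $I(x)$ therefore determines a measure
\[
\mu_p=\sum_ip_i\,\delta_{f(z_i)}\in\mathcal P_D(Y).
\]
With $R$ as in \eqref{eq:R}, set
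\[
\Psi(p)=\frac{V_D(\mu_p)}{D^2}-R(p),\qquad J_x(p)=\Psi(p)-\frac6h\sum_ip_i\,u_i(x).
\]
Note that the formula for $\Psi$ does not involve $x$. By (S2), the function $J_x$ is continuous on the simplex of probability vectors supported in $I(x)$. Choose a maximizer $p(x)$ and define
\[
F_h(x)=b(\mu_{p(x)}).
\]

We first show that
\begin{equation}\label{eq:support}
p_i(x)>0\quad\Longrightarrow\quad u_i(x)\leq2h.
\end{equation}
Suppose that $p=p(x)$ has $p_i>0$ and $u_i(x)>2h$. Choose $z\in Z$ with $d(x,z)<h$. By (W1), some $B_j$ containing $z$ satisfies $p_j\leq w_j$, since otherwise $p$ would have mass greater than $1$. Then $u_j(x)<h$. Move a small mass $t>0$ from $i$ to $j$. By (S2), the term $V_D/D^2$ decreases by at most $4t$. Since $p_j\leq w_j$ and $k\geq1$, the term $R$ increases by at most $2t+o(t)$. Hence $J_x$ increases by at least
\[
\frac{6t}h\bigl(u_i(x)-u_j(x)\bigr)-6t-o(t).
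\]
This is positive for small $t$, contrary to the choice of $p$. So \eqref{eq:support} holds.

If $p_i(x)>0$, then \eqref{eq:support} gives $d(x,z_i)\leq2h+cs\leq8ch$, while (S1) gives $d(F_h(x),f(z_i))\leq36ch$. Since $f$ is $1$-Lipschitz, \eqref{eq:close} follows.

It remains to estimate the Lipschitz constant. Let $x,x'$ be in the domain of $F_h$ and put $\ell=d(x,x')$. If $\ell\geq h$, choose $z\in Z$ with $d(x,z)<h$. Then \eqref{eq:close} yields
\[
d(F_h(x),F_h(x'))\leq88ch+2h+\ell\leq91c\ell\leq\Lambda\ell.
\]

Now suppose that $\ell<h$. Write $p=p(x)$, $q=p(x')$, $\bar p=(p+q)/2$ and $\eta=\|p-q\|_1$. By \eqref{eq:support}, both $p$ and $q$ are supported in $I(x)\cap I(x')$. Consequently, $J_x(p)\geq J_x(\bar p)$ and $J_{x'}(q)\geq J_{x'}(\bar p)$. Adding these inequalities and using that each $u_i$ is $1$-Lipschitz, we get
\begin{equation}\label{eq:upper}
2\Psi(\bar p)-\Psi(p)-\Psi(q)\leq\frac3h\sum_i(q_i-p_i)\bigl(u_i(x)-u_i(x')\bigr)\leq\frac{3\ell\eta}h.
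\end{equation}
On the other hand, (S3) and Lemma~\ref{lem:regularizer}, applied on $I(x)$, give
\begin{equation}\label{eq:lower}
2\Psi(\bar p)-\Psi(p)-\Psi(q)\geq\frac{2\,d(F_h(x),F_h(x'))^2}{\gamma^2D^2}+\frac{\eta^2}{4ek}.
\end{equation}
Combining \eqref{eq:upper} and \eqref{eq:lower}, and then maximizing over $\eta$, we obtain
\[
\frac{2\,d(F_h(x),F_h(x'))^2}{\gamma^2D^2}\leq\frac{3\ell\eta}h-\frac{\eta^2}{4ek}\leq\frac{9ek\,\ell^2}{h^2}.
\]
Since $D=18ch$ and $\sqrt{9e/2}<7/2$, it follows that
\[
d(F_h(x),F_h(x'))\leq63\gamma c\sqrt k\,\ell\leq\Lambda\ell.\qedhere
\]
\end{proof}

We now join the scales.

\begin{proof}[Proof of Theorem~\ref{thm:general}]
For $j\in\Z$, let $G_j$ be the map from Proposition~\ref{prop:scale} with $h=2^{j+2}$. For $x\in X$ and $r>0$ with $r\geq\rho(x)$, define
\[
\Gamma(x,r)=\sigma\bigl(G_j(x),G_{j+1}(x),2^{-j}r-1\bigr)\qquad\text{if }2^j\leq r\leq2^{j+1}.
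\]
Both $G_j(x)$ and $G_{j+1}(x)$ are defined because $\rho(x)\leq2^{j+1}$. The two formulas available when $r$ is a power of $2$ agree.

By \eqref{eq:conical}, the map $\Gamma(\cdot,r)$ is $\Lambda$-Lipschitz on $\{\rho\leq r\}$. If $\rho(x)\leq2^{j+1}$, then \eqref{eq:close} gives
\[
d(G_j(x),G_{j+1}(x))\leq44c\,(2^{j+2}+2^{j+3})+2\rho(x)\leq532c\,2^j.
\]
So $\Gamma(x,\cdot)$ is $532c$-Lipschitz. When $\rho(x)=0$, completeness of $Y$ allows us to define $\Gamma(x,0)=\lim_{r\to0}\Gamma(x,r)$, and both Lipschitz bounds remain valid at $r=0$. For $x\in Z$, this limit is $f(x)$ by \eqref{eq:close}.

Thus $F(x)=\Gamma(x,\rho(x))$ extends $f$. If $\rho(x)\leq\rho(x')=r$, then
\begin{align*}
d(F(x),F(x'))&\leq d\bigl(\Gamma(x,\rho(x)),\Gamma(x,r)\bigr)+d\bigl(\Gamma(x,r),\Gamma(x',r)\bigr)\\
&\leq(532c+\Lambda)\,d(x,x').\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
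By Lemmas~\ref{lem:variance} and~\ref{lem:L1}, the space $Y$ has a concave spread with constant $3$. Apply Theorem~\ref{thm:general} with $m=n+1$ and note that $273\sqrt k+532\leq805\sqrt k$.
\end{proof}

\begin{proof}[Proofs of Corollaries~\ref{cor:doubling} and~\ref{cor:minor}]
Corollary~\ref{cor:doubling} follows from Theorem~\ref{thm:main} and Lemma~\ref{lem:doubling}, since $1610\sqrt{1+N\log5}\leq2700\sqrt N$. Corollary~\ref{cor:minor} follows from Theorem~\ref{thm:general} with $\gamma=3$ and Lemma~\ref{lem:padded}.
\end{proof}

The passage to sparsifiers is the duality argument of Makarychev and Makarychev \cite{MM}. We repeat it to check that it involves only metrics on the given graph.

\begin{proof}[Proof of Corollary~\ref{cor:cut}]
Let $Q=C_0\sqrt{\log r}$ and let $\alpha_e$ be the capacities. For a set $S$ of vertices, write $d_S(u,v)=|1_S(u)-1_S(v)|$. Suppose that no sparsifier of quality $Q$ exists. By Farkas' lemma there are $a_S,b_S\geq0$, indexed by the subsets of $U$, such that
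\begin{equation}\label{eq:farkas}
\sum_Sa_Sd_S\leq\sum_Sb_Sd_S\ \text{ on }U\times U,\qquad\sum_Sa_S\kappa(S)>Q\sum_Sb_S\kappa(S).
\end{equation}
For each $S$, choose a set $\hat S$ of vertices with $\hat S\cap U=S$ whose cut has capacity $\kappa(S)$. Given $\varepsilon>0$, assign to each edge $e=\{u,v\}$ the length
\[
\ell_e=\varepsilon+\sum_Sb_S\,d_{\hat S}(u,v).
\]
The resulting shortest-path metric dominates $\sum_Sb_Sd_{\hat S}$. By \eqref{eq:farkas}, the map $u\mapsto(a_S1_S(u))_S$ from $U$ to a finite-dimensional $\ell_1$-space is therefore $1$-Lipschitz. By Corollary~\ref{cor:minor}, it has a $Q$-Lipschitz extension $(F_S)_S$ to all vertices.

For $0<t<a_S$, the set $\{F_S>t\}$ separates $S$ from $U\setminus S$. Integrating over $t$ and summing over $S$ gives
\[
\sum_Sa_S\kappa(S)\leq\sum_{e=\{u,v\}}\alpha_e\sum_S|F_S(u)-F_S(v)|\leq Q\sum_e\alpha_e\ell_e.
\]
As $\varepsilon\to0$, the right-hand side tends to $Q\sum_Sb_S\kappa(S)$. This contradicts \eqref{eq:farkas}.
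\end{proof}

\section{Optimal lower bounds}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $B$ be the closed unit ball of $E=(\R^N,\|\cdot\|)$. Write $\|\cdot\|_*$ for the dual norm, $B^*$ for its unit ball, and $|\cdot|$ for the Euclidean norm. Put $\delta=N^{-1/2}$ and let $Z_0\subset B$ be a maximal set with pairwise distances at least $\delta$.

The set $Z_0$ has at least two points, and by a volume comparison at most $(1+2/\delta)^N\leq(3\sqrt N)^N$. Lemma~\ref{lem:doubling} shows that it is $5^N$-doubling and satisfies $\Nag(5^N-1,2)$. Covering it by singletons for $s<\delta$ and by itself for $s\geq\delta$ shows that it satisfies $\Nag(0,2\sqrt N)$.

We next construct $X$. Let $\iota\colon E\to\ell_\infty(B^*)$ be the linear isometric embedding $\iota(z)(u)=\langle z,u\rangle$. Let $\varepsilon$ be uniformly distributed on $\{-1,1\}^N$. Khintchine's inequality states that $|a|\leq\sqrt3\,\E|\langle a,\varepsilon\rangle|$ for $a\in\R^N$. By the Hahn--Banach theorem, for each $u\in B^*$ there is a function $g_u$ on $\{-1,1\}^N$ with
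\[
\max_\varepsilon|g_u(\varepsilon)|\leq\sqrt3\,|u|,\qquad\E\,[g_u(\varepsilon)\,\varepsilon]=u.
\]
Define $x_\varepsilon\in\ell_\infty(B^*)$ by $x_\varepsilon(u)=g_u(\varepsilon)$. For both choices of $E$,
\begin{equation}\label{eq:vectors}
\E\,[\varepsilon_jx_\varepsilon]=\iota(e_j),\qquad\|x_\varepsilon\|_\infty\,\|\varepsilon\|_*\leq\sqrt{3N}.
\end{equation}
Let $X$ be the linear span of the vectors $x_\varepsilon$. It is finite-dimensional and contains $\iota(E)$. Put $Z=\iota(Z_0)$ and $f=\iota^{-1}|_Z$.

Suppose that $F\colon X\to E$ is an $L$-Lipschitz extension of $f$. Then $L\geq1$, and $\|F(\iota z)-z\|\leq(L+1)\delta$ for all $z\in B$. Given $\theta>0$, convolution yields a smooth $L$-Lipschitz map $\tilde F$ that is uniformly within $\theta$ of $F$. The linear map
\[
T=\frac1{\vol B}\int_BD\tilde F(\iota z)\,dz
\]
from $X$ to $E$ has norm at most $L$. By \eqref{eq:vectors},
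\begin{equation}\label{eq:trace}
\tr(T\iota)=\E\,\langle Tx_\varepsilon,\varepsilon\rangle\leq L\sqrt{3N}.
\end{equation}

At almost every $z\in\partial B$, the outer unit normal $\nu$ satisfies $\langle z,\nu\rangle=\|\nu\|_*$. Hence
\[
\langle\tilde F(\iota z),\nu\rangle\geq\bigl(1-(L+1)\delta-\theta\bigr)\,\langle z,\nu\rangle.
\]
Integrating over $\partial B$ and applying the divergence theorem to both sides gives
\[
\tr(T\iota)\geq N\bigl(1-(L+1)\delta-\theta\bigr).
\]
We compare this with \eqref{eq:trace} and let $\theta\to0$. The result is $\sqrt N\leq(1+\sqrt3)L+1\leq4L$.
\end{proof}

\section{An obstruction to approximation by minor-free graphs}

\begin{proof}[Proof of Proposition~\ref{prop:question}]
Let $X$ be the geometric realization of the complete graph on $\{1,\dots,t\}$, with edges of length one. As a finite union of intervals, it has Nagata dimension one; see \cite[Section~2]{LS}. For distinct vertices $u,v$, let $S_{uv}$ be the closed half of the edge $uv$ that contains $u$. Two such half-edges that belong to different vertices and lie on different edges are at distance at least $1/2$.

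Let $H$ be a connected weighted graph that is bilipschitz equivalent to a dense set $Z\subset X$. After relabeling and scaling, its vertex set is $Z$ and $d\leq d_H\leq Cd$ for some $C\geq1$. Any two points $z,z'\in Z$ are then joined by a path in $H$ whose vertices lie within $2Cd(z,z')$ of $z$.

Choose $\varepsilon>0$ with $(6C+1)\varepsilon<1/4$. Subdivide every half-edge into segments of length at most $\varepsilon$. For each subdivision point of $X$, choose one point of $Z$ within $\varepsilon$ of it, and call this point $z_u$ in the case of a vertex $u$. Joining consecutive chosen points along $S_{uv}$ gives a walk $W_{uv}$ in $H$ that starts at $z_u$ and stays at distance less than $1/4$ from $S_{uv}$. The walks $W_{uv}$ and $W_{vu}$ end at the same point, and $z_v$ does not lie on $W_{uv}$.

For $u<v$, shorten $W_{vu}$ so that it stops just before it first meets $W_{uv}$. Let $A_u$ be the set of vertices on the resulting walks $W_{uv}$, $v\neq u$. Each $A_u$ is connected in $H$, and any two of these sets are joined by an edge. They are pairwise disjoint: the two walks along one edge are disjoint by construction, and all other pairs of walks from different vertices are separated by the distance bound above. Contracting the sets $A_u$ produces a $K_t$ minor.
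\end{proof}

\end{document}
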